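# Nonlinear Landau damping in a uniform magnetic field: a sharp Diophantine criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the periodic Vlasov–Poisson system near a Maxwellian in a constant magnetic field $\Omega b$, where $|b|=1$. For $\Omega>0$ we prove that nonlinear Landau damping holds uniformly on a Gevrey neighbourhood of the Maxwellian if and only if $\inf_{k\ne0}|k|^2|k\cdot b|>0$. Under this condition the solution scatters, and the electric field decays like $\exp(-ct^{\sigma/3})$ for Gevrey-$1/\sigma$ data with $1/3<\sigma<1$. The exponent $\sigma/3$ is optimal on $\mathbb T^3$. The damping estimates are uniform as $\Omega\to0$, so there is no Bernstein–Landau paradox for these directions. When the condition fails, every neighbourhood of the Maxwellian contains either steady states with nonzero electric field or unstable equilibria.

## 1. Introduction

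Let $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ and $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. We consider $F=\mu+f$ on $\mathbb T^3\times\mathbb R^3$ solving

$$
\partial_tF+v\cdot\nabla_xF+(E+\Omega\, v\times b)\cdot\nabla_vF=0,\qquad E=\alpha\nabla\Delta^{-1}\rho,\qquad \rho=\int f\,dv. \tag{1.1}
$$

Here $\alpha>0$ is arbitrary, $\Omega\ge0$ and $b\in S^2$. The datum $f_0=f(0)$ is always real, with $\iint f_0=0$.

Fix $d\in\{1,2,3\}$. All functions depend on $x$ only through $x_1,\dots,x_d$, so spatial frequencies lie in $\mathbb Z^d\subset\mathbb Z^3$. The main case is $d=3$.

### Previous results

For $\Omega=0$, Mouhot and Villani [MV] proved nonlinear Landau damping. Bedrossian, Masmoudi and Mouhot [BMM] reached all Gevrey indices $\sigma>1/3$, and Grenier, Nguyen and Rodnianski [GNR] simplified the proof. Ionescu, Pausader, Wang and Widmayer [IPWW] reached $\sigma=1/3$.

For $\Omega>0$, Bernstein [Be] found that modes with $k\cdot b=0$ are undamped, however weak the field. This discontinuity at $\Omega=0$ is the *Bernstein–Landau paradox*. The best rigorous results known to us concern the linearized equation:

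- Bedrossian and Wang [BW] treat $b=e_3$ on $\mathbb T^3$. They prove damping of the modes with $k_3\neq0$ and study the Bernstein expansion of the others.
- Charles, Després, Rege and Weder [CDRW] give the spectral decomposition of the perpendicular problem.

The preprint [Ma] states a nonlinear result for a different model, whose force vanishes by assumption on all modes with $k\cdot b=0$. This excludes the Coulomb force. We know of no earlier nonlinear damping theorem for (1.1) on $\mathbb T^3$ with $\Omega>0$.

### New results

Write $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$ and $\hat f(k,\eta)=(2\pi)^{-3}\iint fe^{-ik\cdot x-i\eta\cdot v}\,dx\,dv$. Fix $\sigma\in(1/3,1)$ and $\lambda_0>\lambda_1>0$, and set

$$
\|f\|_\lambda^2=\sum_{|\beta|\le3}\sum_k\int e^{2\lambda\langle k,\eta\rangle^\sigma}|\partial_\eta^\beta\hat f(k,\eta)|^2d\eta,
\qquad
\gamma=\inf_{k\in\mathbb Z^d\setminus\{0\}}|k|^2|k\cdot b| .
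$$

Let $Jv=\Omega\,v\times b$ and $M(t)=\int_0^te^{sJ}ds$. The *profile* of $f$ along the free helical motion is
$$g(t,x,v)=f(t,x+M(t)v,e^{tJ}v).$$

**Theorem 1 (damping).** Assume $\gamma>0$ and let $\Omega_0>0$. There are $\varepsilon_0,c,C>0$ such that, for every $\Omega\in[0,\Omega_0]$ and every $f_0$ with $\varepsilon:=\|f_0\|_{\lambda_0}\le\varepsilon_0$, the following hold.

**(a)** System (1.1) has a global smooth solution, unique among solutions with $\langle v\rangle^2f\in C_tH^5$. There is $g_\infty$ such that

$$
|\rho_k(t)|\le C\varepsilon e^{-\lambda_1\langle k,(k\cdot b)t\rangle^\sigma},\qquad
\|E(t)\|_{L^\infty}+\|g(t)-g_\infty\|_{\lambda_1}\le C\varepsilon e^{-ct^{\sigma/3}} .
$$

**(b)** For fixed $f_0$, the electric fields satisfy $\sup_{t\ge0}\|E^\Omega(t)-E^0(t)\|_{L^2}\to0$ as $\Omega\to0$.

**Theorem 2 (failure).** Assume $\gamma=0$ and $\Omega>0$. For $\varepsilon>0$, let $\mathcal U_\varepsilon$ be the set of data with $\|f_0\|_{\lambda_0}\le\varepsilon$ and $\mu+f_0\ge0$.

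**(a)** If $k\cdot b=0$ for some $k\in\mathbb Z^d\setminus\{0\}$, then every $\mathcal U_\varepsilon$ contains a steady state with $E\not\equiv0$.

**(b)** Otherwise, every $\mathcal U_\varepsilon$ contains a linearly unstable homogeneous steady state. Moreover, there is $c_*>0$, depending on $\varepsilon$, such that for every sufficiently large $t_*$ some solution with datum in $\mathcal U_\varepsilon$ satisfies $\|E(t_*)\|_{L^2}\ge c_*$.

Thus, for $\Omega>0$, **the field tends to zero uniformly on some $\mathcal U_\varepsilon$ if and only if $\gamma>0$.**

**Theorem 3 (the rate is optimal).** Let $d=3$, $\gamma>0$ and $\Omega>0$. Suppose $\omega$ is nonincreasing and $\|E(t)\|_{L^2}\le\omega(t)\|f_0\|_{\lambda_0}$ for all sufficiently small $f_0$. Then $\omega(t)\ge e^{-Ct^{\sigma/3}}$ for large $t$.

For $d=3$, the condition $\gamma>0$ says that $b$ is *badly approximable*. Such directions form a dense null set of full Hausdorff dimension in $S^2$ [S]. An example is $b\parallel(1,2^{1/3},4^{1/3})$. Indeed, for $k\ne0$ the algebraic integer $k_1+2^{1/3}k_2+4^{1/3}k_3$ has norm of modulus at least $1$, and its two other conjugates are $O(|k|)$.

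For $d=2$, the condition holds for almost every $b\in S^2$. The set $\{b:|k\cdot b|<c|k|^{-2}\}$ has measure $O(c|k|^{-3})$, which is summable over $\mathbb Z^2$.

We do not treat $\sigma=1/3$. Theorem 2(b) excludes uniform damping but does not decide the eventual behaviour of each individual solution.

### The idea

Wu and Zhai [WZ], following Chen, Zhang and Zhou [CZZ], stabilize non-resistive MHD with a Diophantine background field. Their dissipation acts only along the field, and the Diophantine inequality converts it into control of every mode at a cost in regularity. We apply this idea to phase mixing, which in (1.1) also acts only along $b$.

In [WZ] the value of the Diophantine exponent is immaterial. Here it is decisive. A mode $k$ refocuses once per gyration, about $\Omega/|k\cdot b|$ times before it is mixed away, and each return produces a Coulomb response of size $|k|^{-2}$. The total response is bounded in $k$ exactly when $\gamma>0$. It need not be small, so the linear theory is not perturbative.

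Our nonlinear scheme borrows the decreasing Gevrey radius of [BMM] and the use of pointwise resolvent bounds from [GNR].

**Conventions.** We write $k_\parallel=k\cdot b$, $k_\perp=k-k_\parallel b$, $\kappa=|k_\parallel|$, and $T=2\pi/\Omega$ if $\Omega>0$. In Sections 2–5 we assume $\gamma>0$ unless stated otherwise. Constants there may depend on $\alpha,b,\Omega_0,\sigma,\lambda_0,\lambda_1$, but not on $\Omega\in[0,\Omega_0]$, frequencies or times.

## 2. The density equation

Put

$$
\eta_k(t)=M(t)^{\mathsf T}k=\int_0^te^{-sJ}k\,ds,\qquad \xi_k(t)=(k,\eta_k(t)).
$$

The curve $\eta_k$ is a helix traversed with speed $|k|$. It satisfies

$$
\eta_k(t)-\eta_k(s)=e^{-sJ}\eta_k(t-s),\qquad \eta_k(t)_\parallel=k_\parallel t,\qquad |\eta_k(t)_\perp|=\frac{2|k_\perp|}{\Omega}\Big|\sin\frac{\Omega t}2\Big|, \tag{2.1}
$$

with the obvious limit at $\Omega=0$. Since $\langle\xi_k(t)\rangle^3\ge|k|^2\kappa t\ge\gamma t$, we have

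$$
\langle\xi_k(t)\rangle\gtrsim(1+t)^{1/3}\qquad(k\ne0,\ t\ge0). \tag{2.2}
$$

Given coefficients $\rho=(\rho_l(t))_{l\neq0}$, set $E_l=-i\alpha l\rho_l/|l|^2$. Define a vector field on phase space by

$$
W[\rho]=\sum_{l\ne0}W_l(t)e^{i\xi_l(t)\cdot(x,v)},\qquad W_l=\big(-M(t)e^{-tJ}E_l,\ e^{-tJ}E_l\big).
$$

It is divergence free because $W_l\cdot\xi_l=0$, and $|W_l|\le\alpha(1+t)|\rho_l|/|l|$. By the chain rule, (1.1) is equivalent to

$$
\partial_tg+W[\rho]\cdot\nabla_{x,v}(\mu+g)=0,\qquad g(0)=f_0, \tag{2.3}
$$

together with $\rho_k(t)=\hat g(t,\xi_k(t))$. The Fourier transform of (2.3) is

$$
\partial_t\hat g(k,\eta)=-\alpha\sum_{l\ne0}\rho_l\frac{e^{-tJ}l\cdot(\eta-\eta_k(t))}{|l|^2}\,\widehat{(\mu+g)}(k-l,\eta-\eta_l(t)).
$$

Integrate in time and use (2.1). For any given $\rho$, the solution of (2.3) satisfies

$$
\hat g(t,\xi_k(t))=S_k(t)-(K_k*\rho_k)(t)+\mathcal N_k[\rho,g](t). \tag{2.4}
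$$

Here $*$ is convolution on $[0,t]$, $S_k(t)=\hat f_0(\xi_k(t))$, and

$$
K_k(t)=\alpha\frac{k\cdot\eta_k(t)}{|k|^2}\,\hat\mu(\eta_k(t)),\qquad \hat\mu(\eta)=e^{-|\eta|^2/2}, \tag{2.5}
$$

$$
\mathcal N_k[\rho,g](t)=-\alpha\sum_{l\ne0}\int_0^t\rho_l(s)\frac{l\cdot\eta_k(t-s)}{|l|^2}\,\hat g\big(s,\xi_k(t)-\xi_l(s)\big)\,ds .
$$

The next lemma counts the returns of the helix.

**Lemma 2.1.** Let $m_k=|k|^{-1}(1+\Omega/|k_\parallel|)$. Then

$$
\sup_{\eta\in\mathbb R^3}\int_{\mathbb R}\langle\eta-\eta_k(t)\rangle^{-4}dt\lesssim m_k,\qquad \frac{m_k}{|k|}\le\frac1{|k|^2}+\frac\Omega\gamma\lesssim1 .
$$

*Proof.* The second assertion follows from the definition of $\gamma$.

For the first, we claim that $\{t:|\eta_k(t)|\le2\}$ has measure $O(m_k)$. This is clear if $\Omega=0$ or $\kappa\ge|k|/2$. Otherwise $|k_\perp|\ge|k|/2$. By (2.1), points of this set then satisfy $|t|\le2/\kappa$ and $\operatorname{dist}(t,T\mathbb Z)\le2\pi/|k|$. The interval $|t|\le 2/\kappa$ meets $O(1+\Omega/\kappa)$ periods, which proves the claim.

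By the first identity in (2.1), the helix therefore spends time $O(m_k)$ in any unit cube. Now sum over unit cubes. ∎

## 3. Linear theory

Write $\widetilde K(z)=\int_0^\infty e^{-zt}K(t)dt$ and $D_k=1+\widetilde K_k$. Define

$$
Z(\zeta)=\int_0^\infty e^{-\zeta\tau-\tau^2/2}d\tau .
$$

Integration by parts gives $|Z(\zeta)|\le2/|\zeta|$ for $\operatorname{Re}\zeta\ge0$. Also $\operatorname{Re}Z(iy)=\sqrt{\pi/2}\,e^{-y^2/2}$ for real $y$.

Put $q(t)=|\eta_k(t)_\perp|^2/2=|k_\perp|^2\Omega^{-2}(1-\cos\Omega t)$. Then

$$
k\cdot\eta_k(t)=\kappa^2t+q'(t)=\tfrac12\tfrac{d}{dt}|\eta_k(t)|^2. \tag{3.1}
$$

The following lemma isolates one term of Bernstein's expansion in cyclotron harmonics. It does not require $\gamma>0$. For later use we allow two transverse profiles,

$$\psi_0(q)=e^{-q},\qquad\psi_1(q)=(1-\tfrac45q)e^{-q}.$$

**Lemma 3.1.** Let $\Omega>0$, $k_\parallel=\kappa>0$, $u\in\mathbb R$ and $\psi\in\{\psi_0,\psi_1\}$. Let $K$ be the kernel (2.5) with $\hat\mu(\eta)$ replaced by $\psi(|\eta_\perp|^2/2)e^{iu\eta_\parallel-\eta_\parallel^2/2}$. Set

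$$
c_n=\frac1T\int_{-T/2}^{T/2}q'(t)\psi(q(t))e^{-in\Omega t}dt,\qquad n\in\mathbb Z .
$$

Then $c_n\in i\mathbb R$ and $|c_n|\le C\Omega$. If $\operatorname{Re}\zeta\ge0$ and $\kappa|\zeta-iu|\le\Omega/2$, then

$$
\Big|\widetilde K(in\Omega+\kappa\zeta)-\frac{\alpha c_n}{|k|^2\kappa}Z(\zeta-iu)\Big|\le C\alpha\Big(\frac1{|k|^2}+\frac1{\Omega|k|}\Big).
$$

The constant $C$ is absolute.

*Proof.* The function $Q=q'\psi(q)$ is smooth, periodic, real and odd, so $c_n\in i\mathbb R$. Since $q$ is monotone on each half period, $|c_n|\le\frac2T\int_0^\infty|\psi|\le C\Omega$. Since $|q'|\le|k|\sqrt{2q}$, we have $|Q|\le C|k|$, and hence $\sum_m|c_m|^2\le C|k|^2$.

By (3.1),
$$K=\alpha|k|^{-2}\big(\kappa^2t\,\psi(q)+Q\big)e^{iu\kappa t-\kappa^2t^2/2}.$$
The first summand has $L^1$ norm at most $C\alpha|k|^{-2}$. The transform of the second at $in\Omega+\kappa\zeta$ is

$$
\frac{\alpha}{|k|^2\kappa}\sum_mc_m\,Z\Big(\zeta-iu+\frac{i(n-m)\Omega}\kappa\Big).
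$$

By Cauchy–Schwarz, the terms with $m\ne n$ contribute at most
$$\frac{\alpha}{|k|^{2}}\sum_{m\ne n}\frac{4|c_m|}{\Omega|n-m|}\le \frac{C\alpha}{\Omega|k|}.\qquad∎$$

**Proposition 3.2 (uniform Penrose bound).** There is $\theta_0>0$ such that $|D_k(z)|\ge\theta_0$ for all $k\ne0$, $\operatorname{Re}z\ge0$ and $\Omega\in[0,\Omega_0]$.

*Proof.* Since $K_{-k}=K_k$, we may assume $k_\parallel>0$.

*Step 1: fixed $k$.* Let $\Phi(t)=e^{-\kappa^2t^2/2}e^{-q(t)}$, so that $K_k=-\alpha|k|^{-2}\Phi'$. The factor $e^{-q}$ is the characteristic function of a symmetric probability measure with finite moments. For $\Omega>0$ this follows by expanding in powers of $\cos\Omega t$, and for $\Omega=0$ the measure is Gaussian. Convolving this measure with a Gaussian of variance $\kappa^2>0$ gives
$$\Phi(t)=\int\cos(ut)P(u)\,du,$$
with $P$ even, continuous and strictly positive. For $\operatorname{Re}z>0$ we obtain

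$$
D_k(z)=1+\frac\alpha{|k|^2}\int\frac{u^2}{z^2+u^2}P(u)\,du .
$$

This has nonzero imaginary part unless $z$ is real, in which case it is at least $1$.

On the imaginary axis, $D_k(i\omega)=1+\alpha|k|^{-2}(1-i\omega\widetilde\Phi(i\omega))$. Thus $D_k(0)>1$, and $\operatorname{Im}D_k(i\omega)=-\pi\alpha|k|^{-2}\omega P(\omega)\neq0$ for $\omega\ne0$.

Since $D_k\to1$ at infinity, $\inf_{\operatorname{Re}z\ge0}|D_k|>0$. The kernel $K_k\in L^1$ depends continuously on $\Omega\in[0,\Omega_0]$, because $|K_k|\le\alpha te^{-\kappa^2t^2/2}$. This gives a uniform bound for any finite set of $k$. The maximum principle for $1/D_k$ also shows that it suffices to treat imaginary $z$ from now on.

*Step 2: large $k$, weak field.* We have

$$
|K_k(t)|\le\alpha|k|^{-1}|\eta_k(t)|e^{-|\eta_k(t)|^2/2}. \tag{3.2}
$$

Lemma 2.1 gives $\|K_k\|_{L^1}\lesssim|k|^{-2}+\Omega/\gamma$. So there is $\Omega_1>0$ such that $|D_k|\ge1/2$ when $\Omega\le\Omega_1$ and $|k|$ is large.

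*Step 3: large $k$, $\Omega_1\le\Omega\le\Omega_0$.* Write $\omega=n\Omega+\kappa y$ with $\kappa|y|\le\Omega/2$. By Lemma 3.1,

$$
D_k(i\omega)=1+i\Lambda Z(iy)+O(|k|^{-1}),\qquad \Lambda\in\mathbb R,\quad|\Lambda|\le\Lambda_0:=C\alpha\Omega_0/\gamma .
$$

The function $1+i\Lambda Z(iy)$ has no zeros, since its imaginary part vanishes only when $\Lambda=0$. It tends to $1$ as $|y|\to\infty$, uniformly for $|\Lambda|\le\Lambda_0$. By compactness its modulus is bounded below, which proves the claim for large $k$. ∎

Let $R_k$ be the continuous solution of the Volterra equation $R_k+K_k*R_k=K_k$. Then $(I+K_k*)^{-1}=I-R_k*$.

**Proposition 3.3.** There is $\delta_0>0$ such that $|R_k(t)|\lesssim|k|^{-1}e^{-\delta_0|\eta_k(t)|}$.

*Proof.* We conjugate by an exponential weight, in the manner of Combes and Thomas [CT]. By Proposition 3.2, the Paley–Wiener theorem and causality, $(I+K_k*)^{-1}$ has norm at most $1/\theta_0$ on $L^2(0,t_1)$ for every $t_1$.

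Let $\chi(t)=e^{\delta_0|\eta_k(t)|}$ with $\delta_0\le1$. By (2.1),
$$\chi(t)\le\chi(s)\chi(t-s),\qquad|\chi(t)-\chi(s)|\le\chi(s)(\chi(t-s)-1).$$
Hence

$$
(I+K_k*)(\chi R_k)=\chi K_k+e,\qquad |e|\le\big((\chi-1)|K_k|\big)*|\chi R_k| .
$$

By (3.2) and Lemma 2.1,
$$\|(\chi-1)K_k\|_{L^1}\lesssim\delta_0,\qquad\|\chi K_k\|_{L^2}^2\lesssim m_k|k|^{-2}\lesssim|k|^{-1}.$$
For small $\delta_0$ we can absorb $e$ in $L^2(0,t_1)$. Letting $t_1\to\infty$ gives $\|\chi R_k\|_{L^2}\lesssim|k|^{-1/2}$. Finally,

$$
\chi|R_k|\le\chi|K_k|+\|\chi K_k\|_{L^2}\|\chi R_k\|_{L^2}\lesssim|k|^{-1}.\qquad∎
$$

## 4. Nonlinear estimates

Set $\delta=(3\sigma-1)/12$, so that $0<\delta<1/6$ and $4\delta<\sigma$. Fix an integer $N\ge10+1/\delta$. For $n\in\{N,N+1,N+2\}$ define

$$
\lambda(t)=\lambda_1+\tfrac13(\lambda_0-\lambda_1)\big(1+(1+t)^{-\delta}\big),\qquad A_t(\xi)=e^{\lambda(t)\langle\xi\rangle^\sigma}\langle\xi\rangle^n,
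$$

$$
\|h\|_{X^n_t}^2=\sum_{|\beta|\le3}\|A_t\,\partial_\eta^\beta\hat h\|_{\ell^2_kL^2_\eta}^2,\qquad \|g\|_{X^n}=\sup_{t\ge0}\|g(t)\|_{X^n_t},
$$

$$
\|\rho\|_{Y^n}^2=\sum_{k\ne0}\sup_{t\ge0}\big(w_k(t)|\rho_k(t)|\big)^2,\qquad w_k(t)=\frac{(1+t)^3A_t(\xi_k(t))}{|k|}.
$$

The Banach space $Y^n$ consists of sequences of continuous functions with $\rho_{-k}=\overline{\rho_k}$ and finite norm.

We use three elementary facts. First, subadditivity of $\langle\cdot\rangle^\sigma$ gives

$$
A_t(\xi+y)\lesssim A_t(\xi)A_t(y)\big(\langle\xi\rangle^{-n}+\langle y\rangle^{-n}\big). \tag{4.1}
$$

Second, Sobolev embedding on unit balls in $\eta$ gives

$$
\|G(s)\|_{\ell^2}\lesssim\|g(s)\|_{X^n_s},\qquad G_k(s):=\sup_\eta A_s(k,\eta)|\hat g(s,k,\eta)|. \tag{4.2}
$$

Third, for $0\le s\le t$ and $k\neq0$, let
$$\Theta=\frac{A_t(\xi_k(t))}{A_s(\xi_k(t))}=e^{-(\lambda(s)-\lambda(t))\langle\xi_k(t)\rangle^\sigma}.$$
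Then

$$
\Big(\frac{1+t}{1+s}\Big)^4\Theta^{1/2}\lesssim1. \tag{4.3}
$$

This is trivial if $1+t\le2(1+s)$. Otherwise $\lambda(s)-\lambda(t)\gtrsim(1+t)^{-\delta}$, and (2.2) gives $\Theta\le\exp(-c(1+t)^{\sigma/3-\delta})$.

**Lemma 4.1.** Let $n\in\{N,N+1\}$. Then $\|S\|_{Y^n}\lesssim\|f_0\|_{\lambda_0}$, and $(I+K*)^{-1}$ is bounded on $Y^n$.

*Proof.* The first bound follows from (4.2) and (4.3) with $s=0$. For the second, (2.1), (4.1) and (4.3) give
$$w_k(t)\lesssim w_k(s)A_0(0,\eta_k(t-s)).$$
Since $\sigma<1$, Proposition 3.3 and Lemma 2.1 give
$$\int_0^\infty|R_k(\tau)|A_0(0,\eta_k(\tau))\,d\tau\lesssim m_k/|k|\lesssim1.\qquad∎$$

The next lemma controls plasma echoes and cyclotron returns together.

**Lemma 4.2.** For $k,l\ne0$, put

$$
y=\xi_k(t)-\xi_l(s),\qquad \Gamma=\frac{|l\cdot\eta_k(t-s)|}{|k||l|}.
$$

Then
$$\int_0^t\Theta^{1/2}\,\Gamma\,\langle y\rangle^{-N}ds\lesssim\langle k-l\rangle^{-4}.$$

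*Proof.* Let $j=k-l$, so that $|j|\le|y|$.

*Step 1: the size of $\Gamma$.* By (2.1),
$$l\cdot\eta_k(t-s)=e^{-sJ}l\cdot\big(\eta_k(t)-\eta_l(s)-\eta_j(s)\big).$$
Splitting $\eta_j(s)$ into its perpendicular and parallel parts gives

$$
|k|\Gamma\le|y|+|j|\Big(\min\{s,2/\Omega\}+\frac{s|l_\parallel|}{|l|}\Big).
$$

Multiply by $m_l/|l|=|l|^{-2}(1+\Omega/|l_\parallel|)$ and use

$$
\frac{m_l}{|l|}\lesssim1,\qquad \frac{m_l}{|l|}\min\{s,2/\Omega\}\le\frac s{|l|^2}+\frac2\gamma,\qquad \frac{m_l}{|l|}\,\frac{s|l_\parallel|}{|l|}\le\frac{(1+\Omega_0)s}{|l|^2}.
$$

Both $|l|/|k|$ and $|k|/|l|$ are at most $1+|j|$. Therefore

$$
m_l\Gamma\lesssim\langle y\rangle^2\Big(1+\mathbf 1_{j\ne0}\frac s{|k|^2}\Big). \tag{4.4}
$$

*Step 2: the echo gain.* We claim that

$$
\Theta^{1/2}\frac s{|k|^2}\lesssim\langle y\rangle^{1/\delta}\qquad\text{if }j\ne0. \tag{4.5}
$$

This is trivial unless $s$ is large, $|k|\le s^{1/2}$ and $\langle y\rangle\le s^\delta$. Assume these three conditions. Then $|j|\le s^\delta$ and $|k_\parallel t-l_\parallel s|\le s^\delta$. The Diophantine condition applied to $j$ gives

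$$
\kappa(t-s)\ge|j_\parallel|s-|k_\parallel t-l_\parallel s|\ge\gamma s^{1-2\delta}-s^\delta\gtrsim s^{1-2\delta}.
$$

Recall that $\langle\xi_k(t)\rangle\ge\kappa t$. If $t\ge2s$, then
$$-\log\Theta\gtrsim s^{-\delta}s^{\sigma(1-2\delta)}\ge s^\delta.$$
If $t\le2s$, we use $\kappa\le s^{1/2}$ and $\sigma<1$ to obtain

$$
-\log\Theta\gtrsim\frac{t-s}{s^{1+\delta}}(\kappa s)^\sigma=\kappa(t-s)\,\kappa^{\sigma-1}s^{\sigma-1-\delta}\gtrsim s^{\frac{3\sigma-1}2-3\delta}=s^{3\delta}.
$$

In both cases $s\,\Theta^{1/2}\lesssim1$, which proves (4.5).

*Step 3: integration.* By (4.4), (4.5) and the choice of $N$, the integrand is at most
$$Cm_l^{-1}\langle y\rangle^{-8}\le Cm_l^{-1}\langle j\rangle^{-4}\langle\eta_k(t)-\eta_l(s)\rangle^{-4}.$$
Apply Lemma 2.1 to the helix $\eta_l$. ∎

**Proposition 4.3.** For $n\in\{N,N+1\}$,
$$\|\mathcal N[\rho,g]\|_{Y^n}\lesssim\|\rho\|_{Y^n}\|g\|_{X^n}.$$

*Proof.* Let $U_l=\sup_tw_l|\rho_l|$. By (4.1),

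$$
w_k(t)|\mathcal N_k(t)|\lesssim\sum_{l\ne0}U_l\int_0^t\Big(\frac{1+t}{1+s}\Big)^3\Theta\,\Gamma\,\big(\langle\xi_l(s)\rangle^{-N}+\langle y\rangle^{-N}\big)G_{k-l}(s)\,ds .
$$

For the first term, $\Gamma\le t$ and (4.3) give $(\frac{1+t}{1+s})^3\Theta\Gamma\lesssim1+s$. Also $\langle\xi_l(s)\rangle^{-N}\lesssim|l|^{-4}(1+s)^{-3}$, by (2.2) and $N\ge13$. For the second term we use (4.2), (4.3) and Lemma 4.2. Altogether,

$$
\sup_tw_k|\mathcal N_k|\lesssim\int_0^\infty\sum_{l\neq0}\frac{U_l}{|l|^4}G_{k-l}(s)\frac{ds}{(1+s)^2}+\|g\|_{X^n}\sum_{l\neq0}\frac{U_l}{\langle k-l\rangle^{4}} .
$$

Take the $\ell^2_k$ norm, and use (4.2) with the inequalities of Minkowski and Young. ∎

**Proposition 4.4.** Let $n\in\{N,N+1\}$ and $W=W[\rho]$. Then

$$
\|W\cdot\nabla h\|_{X^n_t}\lesssim(1+t)^{-2}\|\rho\|_{Y^n}\|h\|_{X^{n+1}_t}. \tag{4.6}
$$

If $\|\rho\|_{Y^n}$ is sufficiently small, the solution of $\partial_th+W\cdot\nabla h=H$ satisfies

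$$
\|h\|_{X^n}\le\|h(0)\|_{X^n_0}+\int_0^\infty\|H(t)\|_{X^n_t}dt. \tag{4.7}
$$

*Proof.* Write $A=A_t$, and use the same letter for the Fourier multiplier. Set $a_l=A(\xi_l(t))|W_l(t)|$, so that $\|a\|_{\ell^2}\lesssim(1+t)^{-2}\|\rho\|_{Y^n}$. Since $\langle l\rangle^{-2}\in\ell^2(\mathbb Z^3)$, every sequence $e$ satisfies

$$
\Big\|\sum_l\big(\langle l\rangle^{-2}+\langle k-l\rangle^{-2}\big)a_le_{k-l}\Big\|_{\ell^2_k}\lesssim\|a\|_{\ell^2}\|e\|_{\ell^2}. \tag{4.8}
$$

With (4.1), this gives the product bound $\|A(Wh)\|_{L^2}\lesssim\|a\|_{\ell^2}\|Ah\|_{L^2}$. Moreover,

$$
v^\beta W\cdot\nabla h=W\cdot\nabla(v^\beta h)-\sum_i\beta_iW^{v_i}v^{\beta-e_i}h, \tag{4.9}
$$

where $W^{v_i}$ are the velocity components of $W$. These two facts prove (4.6).

For (4.7) we need the commutator bound

$$
|A(y+\xi)-A(y)|\langle y\rangle\lesssim A(\xi)A(y)\big(\langle\xi\rangle^{-2}+\langle y\rangle^{-2}\big)\langle y\rangle^{\sigma/2}\langle y+\xi\rangle^{\sigma/2}. \tag{4.10}
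$$

If $\langle y\rangle\le2\langle\xi\rangle$, both $A(y+\xi)$ and $A(y)$ are $O(A(\xi)A(y)\langle y\rangle^{-n})$, and (4.10) follows. Otherwise $\langle y+\tau\xi\rangle\approx\langle y\rangle$ for $0\le\tau\le1$. The mean value theorem then bounds the left side by
$$C\langle\xi\rangle e^{\lambda(t)\langle\xi\rangle^\sigma}\langle y\rangle^\sigma A(y),$$
which again gives (4.10).

Let $\mathcal D$ be the $X^n_t$ norm of $h$ with the additional weight $\langle k,\eta\rangle^{\sigma/2}$. Apply $Av^\beta$ to the equation, use (4.9), and pair with $A(v^\beta h)$. The operator $W\cdot\nabla$ is skew-symmetric, so only its commutator with $A$ contributes. By (4.8), (4.10) and the product bound,

$$
\frac12\frac d{dt}\|h\|_{X^n_t}^2+|\lambda'(t)|\,\mathcal D^2\le C(1+t)^{-2}\|\rho\|_{Y^n}\mathcal D^2+\|H\|_{X^n_t}\|h\|_{X^n_t}.
$$

Since $|\lambda'(t)|\gtrsim(1+t)^{-2}$, the first term on the right is absorbed. This gives (4.7).

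To justify the computation, note that $W$ and all its $(x,v)$-derivatives are bounded. The solution given by characteristics therefore has $\langle v\rangle^3h\in H^m$ for every $m$. Replace $\langle\cdot\rangle^\sigma$ by $\min\{\langle\cdot\rangle,L\}^\sigma$ in $A$, in $\mathcal D$, and in the last two factors of (4.10). All norms are then finite, and the same proofs of (4.1) and (4.10) give constants independent of $L\geq1$. Finally let $L\to\infty$. ∎

## 5. Proofs of Theorems 1 and 3

**Existence.** For small $\rho\in Y^{N+1}$, let $g[\rho]$ solve the linear transport equation (2.3). Proposition 4.4 with $H=-W[\rho]\cdot\nabla\mu$ gives

$$
\|g[\rho]\|_{X^{N+1}}\lesssim\varepsilon+\|\rho\|_{Y^{N+1}}.
$$

The difference $g[\rho]-g[\rho']$ is transported by $W[\rho]$, with zero datum and source $-W[\rho-\rho']\cdot\nabla(\mu+g[\rho'])$. Hence

$$
\|g[\rho]-g[\rho']\|_{X^N}\lesssim\|\rho-\rho'\|_{Y^N}.
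$$

Define
$$\mathcal T\rho=(I+K*)^{-1}\big(S+\mathcal N[\rho,g[\rho]]\big).$$
Lemma 4.1 and Proposition 4.3 give

$$
\|\mathcal T\rho\|_{Y^{N+1}}\le C_1\varepsilon+C\|\rho\|_{Y^{N+1}}\big(\varepsilon+\|\rho\|_{Y^{N+1}}\big).
$$

For small $\varepsilon$, the map $\mathcal T$ therefore preserves the ball $\{\|\rho\|_{Y^{N+1}}\le2C_1\varepsilon\}$. On this ball, bilinearity of $\mathcal N$ gives
$$\|\mathcal T\rho-\mathcal T\rho'\|_{Y^N}\lesssim\varepsilon\|\rho-\rho'\|_{Y^N}.$$
The ball is complete in the $Y^N$ metric by Fatou's lemma, so $\mathcal T$ has a fixed point $\rho$.

By (2.4), the fixed point satisfies $\rho_k(t)=\hat g(t,\xi_k(t))$ for $k\ne0$. The integral $\iint g=0$ is conserved. We have thus solved (1.1) globally, with

$$
\|\rho\|_{Y^{N+1}}+\|g\|_{X^{N+1}}\lesssim\varepsilon,\qquad \|\rho-(I+K*)^{-1}S\|_{Y^{N+1}}\lesssim\varepsilon^2. \tag{5.1}
$$

**Decay and scattering.** Since $\lambda(t)-\lambda_1\ge(\lambda_0-\lambda_1)/3$, (2.2) and (5.1) give

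$$
\sum_{l\neq0}e^{\lambda_1\langle\xi_l(t)\rangle^\sigma}\big(|\rho_l(t)|+|W_l(t)|\big)\lesssim\varepsilon e^{-ct^{\sigma/3}}.
$$

This proves the bounds on $\rho_k$ and $E$. By (2.3), (4.9) and subadditivity of $\langle\cdot\rangle^\sigma$, it also gives
$$\|\partial_tg\|_{\lambda_1}\lesssim\varepsilon e^{-ct^{\sigma/3}}\|\mu+g\|_{X^N}.$$
Integrating in time and decreasing $c$ gives the convergence to $g_\infty$.

**Uniqueness and the weak-field limit.** Let $F$ be the solution just constructed. Let $F'$ be a solution in the stated class, with the same datum and with field strength $\Omega'$. Then $h=F-F'$ solves

$$
\big(\partial_t+v\cdot\nabla_x+(E'+\Omega'v\times b)\cdot\nabla_v\big)h=-\big(E-E'+(\Omega-\Omega')v\times b\big)\cdot\nabla_vF .
$$

Since $\|E-E'\|_{L^2}\lesssim\|\langle v\rangle^2h\|_{L^2}$, we obtain

$$
\frac d{dt}\|\langle v\rangle^2h\|_{L^2}\lesssim\big(\|E'\|_{L^\infty}+\|\langle v\rangle^2\nabla_vF\|_{L^\infty_xL^2_v}\big)\|\langle v\rangle^2h\|_{L^2}+|\Omega-\Omega'|\,\|\langle v\rangle^3\nabla_vF\|_{L^2}.
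$$

By (5.1), the norms of $F$ here are bounded on bounded time intervals, uniformly in $\Omega$. Gronwall's inequality with $\Omega'=\Omega$ gives uniqueness. With $\Omega'=0$, it gives $E^\Omega\to E^0$ in $L^2$, uniformly on bounded time intervals. The uniform decay in (a) handles large times. This proves Theorem 1. ∎

**Proof of Theorem 3.** Let $Q$ be a large integer. Dirichlet's theorem gives $k\in\mathbb Z^3\setminus\{0\}$ with $|k|\lesssim Q$ and $\kappa\lesssim Q^{-2}$. Set $t_0=Q/\kappa\gtrsim Q^3$ and $t_1=(Q+1)/\kappa$.

Take a smooth $\chi$ supported in the unit ball, with $\chi(0)=1$. Let $f_0$ be the real function with spatial frequencies $\pm k$ and $\hat f_0(k,\eta)=\chi(\eta-\eta_k(t_1))$. Since $|\eta_k(t_1)|\le Q+1+2|k|/\Omega$, we have $\|f_0\|_{\lambda_0}\le e^{CQ^\sigma}$, where $C$ now depends on $\Omega$.

The source $S_k$ vanishes on $[0,t_0]$, and $S_k(t_1)=1$. Hence $\rho_k^{\rm lin}=(I+K_k*)^{-1}S_k$ vanishes on $[0,t_0]$, and

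$$
1\le(1+\|K_k\|_{L^1})\sup_{t\ge t_0}|\rho^{\rm lin}_k(t)|\lesssim\sup_{t\ge t_0}|\rho^{\rm lin}_k(t)|.
$$

Apply the hypothesis to $rf_0$ and let $r\to0$, using the second bound in (5.1). This gives $\omega(t_0)\gtrsim Q^{-1}e^{-CQ^\sigma}$. Given a large $t$, choose $Q\approx t^{1/3}$ with $t_0\ge t$, and use monotonicity of $\omega$. ∎

## 6. Proof of Theorem 2

In this section $\Omega>0$ is fixed and $\gamma=0$.

### 6.1. Resonant directions

Suppose $k\cdot b=0$ with $k\neq0$. Choose $a\in\mathbb R^3$ with $Ja=k$. Since $J$ is antisymmetric, $a\cdot k=0$.

For a potential $\phi(k\cdot x)$, the field $E=-k\phi'(k\cdot x)$ is orthogonal to $a$. Both $|v|^2/2+\phi(k\cdot x)$ and $k\cdot x+a\cdot v$ are then constant along characteristics. Therefore

$$
F=\mu(v)e^{-\phi(k\cdot x)}\big(1+p\cos(k\cdot x+a\cdot v)\big),\qquad0<p<1,
$$

is a positive stationary solution of the Vlasov equation. Poisson's equation for the $2\pi$-periodic function $\phi(s)$ can be written as

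$$
\phi=\alpha(\alpha-|k|^2\partial_s^2)^{-1}\Big[e^{-\phi}-1+\phi+p\,e^{-|a|^2/2}e^{-\phi}\cos s\Big].
$$

Work in the Banach algebra of real periodic functions with norm $\sum_je^{|j|}|\phi_j|$. For small $p$, the right side is a contraction on a ball of radius $O(p)$. Its fixed point is not constant, because of the term containing $\cos s$. Since $\sigma<1$, we have $\|F-\mu\|_{\lambda_0}=O(p)$. Poisson's equation gives $\iint(F-\mu)=0$. This proves (a).

### 6.2. Unstable equilibria near the Maxwellian

Now assume $k\cdot b\ne0$ for all $k\ne0$. We add to $\mu$ a faint, fast beam whose perpendicular velocities form a ring. That such distributions can drive cyclotron instabilities goes back to Harris [H]. For $u>0$ and $0<p<1$, set

$$
F_*=(1-p)\mu+p\nu,\qquad \nu(v)=\tfrac15(1+2|v_\perp|^2)\,\mu(v+ub).
$$

The function $F_*$ is positive, has mass one, and is invariant under rotations about $b$. It is therefore a steady state. Also
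$$\hat\nu(\eta)=\psi_1(|\eta_\perp|^2/2)e^{iu\eta_\parallel-\eta_\parallel^2/2}.$$
Let $K_k^*$ be the kernel (2.5) with $\hat F_*$ in place of $\hat\mu$, and let $D_k^*=1+\widetilde K_k^*$.

**Lemma 6.1.** One can choose $u$ and $p$ so that $\|F_*-\mu\|_{\lambda_0}\le\varepsilon/2$ and some $D_k^*$ has a zero with positive real part.

*Proof. Step 1: choice of frequencies.* For every $\ell>0$ there is a sequence of frequencies with

$$
|k|\to\infty,\qquad k_\parallel=\kappa>0,\qquad|k|^2\kappa\to\ell .
$$

Indeed, choose $k^{(i)}$ with $\ell_i=|k^{(i)}|^2|k^{(i)}\cdot b|\to0$, and take $k=\pm\lfloor(\ell/\ell_i)^{1/3}\rfloor k^{(i)}$.

*Step 2: the limiting dispersion relation.* Along this sequence, choose integers $n$ with $n\Omega/|k_\perp|\to1/2$. Substitute $t=\tau/|k_\perp|$ in the definition of $c_n$. On $|t|\le T/2$ we have $q\ge2\tau^2/\pi^2$ and $|q'|\le|k_\perp||\tau|$. Dominated convergence gives

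$$
Tc_n\to\int_{\mathbb R}\tau\,\psi(\tau^2/2)e^{-i\tau/2}d\tau .
$$

For $\psi_0$ this integral is $-iI$, where $I=\frac12\sqrt{2\pi}\,e^{-1/8}$. For $\psi_1$ we use
$$\int\tau^3e^{-\tau^2/2-iw\tau}d\tau=(3-w^2)\int\tau e^{-\tau^2/2-iw\tau}d\tau$$
with $w=1/2$. The integral is then $(1-\frac25\cdot\frac{11}4)(-iI)=iI/10$.

By Lemma 3.1, locally uniformly in $\operatorname{Re}\zeta>0$,

$$
D_k^*(in\Omega+\kappa\zeta)\to D_\infty(\zeta):=1-i\Lambda\Big[(1-p)Z(\zeta)-\frac p{10}Z(\zeta-iu)\Big],\qquad\Lambda=\frac{\alpha I}{T\ell}.
$$

Every $\Lambda>0$ is available, since $\ell>0$ is arbitrary.

*Step 3: an unstable root.* As $x\downarrow0$, the ratio $\operatorname{Re}Z(x+iu)/Z(x)$ tends to $e^{-u^2/2}$. Fix $x>0$ so small that

$$
\frac p{1-p}:=\frac{10\operatorname{Re}Z(x+iu)}{Z(x)}\in\big(0,\,11e^{-u^2/2}\big).
$$

This defines $p$. At $\zeta_0=x+iu$, the bracket in $D_\infty$ equals $i(1-p)\operatorname{Im}Z(\zeta_0)$. Moreover,

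$$
\operatorname{Im}Z(\zeta_0)=-\int_0^\infty e^{-x\tau-\tau^2/2}\sin(u\tau)\,d\tau<0,
$$

because the factor multiplying the sine is positive and strictly decreasing.

Choose $\Lambda=\big((1-p)|\operatorname{Im}Z(\zeta_0)|\big)^{-1}$. Then $D_\infty(\zeta_0)=0$, while $D_\infty\to1$ at infinity. By Hurwitz's theorem, $D_k^*$ has a zero with positive real part for all $k$ far enough along the sequence.

Finally, $\|F_*-\mu\|_{\lambda_0}=p\|\nu-\mu\|_{\lambda_0}\lesssim(1+u)^3e^{-u^2/2}$. This is at most $\varepsilon/2$ if $u$ was chosen large. ∎

### 6.3. Nonlinear instability

We follow the method of Guo and Strauss [GS]. Constants may now depend on $F_*$.

Let $\mathcal H=L^2(\langle v\rangle^4dx\,dv)$, and let $E[h]$ be the field generated by the nonzero modes of $\int h\,dv$. Then $h=F-F_*$ solves

$$
\partial_th=Lh-E[h]\cdot\nabla_vh,\qquad Lh=L_0h-E[h]\cdot\nabla_vF_*,\qquad L_0=-v\cdot\nabla_x-Jv\cdot\nabla_v .
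$$

**A fastest growing mode.** The operator $L_0$ generates a unitary group on $\mathcal H$, with
$$\widehat{e^{sL_0}h}(k,\eta)=\hat h(k,\eta_k(s)+e^{-sJ}\eta).$$
For $\operatorname{Re}z>0$, the equation $L\Psi=z\Psi$ is equivalent to

$$
\Psi=-\int_0^\infty e^{-zs}e^{sL_0}\big(E[\Psi]\cdot\nabla_vF_*\big)ds. \tag{6.1}
$$

If we insert the field of the density $e^{ik\cdot x}$ on the right, the result has density $-\widetilde K_k^*(z)e^{ik\cdot x}$. Hence the zero found in Lemma 6.1 is an eigenvalue of $L$.

The operator $L-L_0$ is compact, because $E:\mathcal H\to H^1(\mathbb T^3)$ is bounded. We use the following standard fact about a compact perturbation of the generator of a unitary group [EN, IV.2.11–2.12]. For each $w>0$, its spectrum in $\operatorname{Re}z\ge w$ consists of finitely many eigenvalues. If some eigenvalue has positive real part, the growth bound of the semigroup is the largest real part of an eigenvalue.

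Thus there is an eigenvalue $z_*$, with $a:=\operatorname{Re}z_*>0$, such that

$$
\|e^{tL}\|_{\mathcal H\to\mathcal H}\lesssim e^{3at/2}. \tag{6.2}
$$

By translation invariance, we may choose an eigenfunction $\Psi$ with a single spatial frequency $k$. Its field is nonzero, since $L_0$ is skew-adjoint. In particular $k\neq0$.

Since $|\nabla F_*|\lesssim\langle v\rangle F_*$, formula (6.1) gives $|\Psi|\le C_2\langle v\rangle F_*$. Since $|\eta_k(s)|\le|k|s$, it also gives, for $|\beta|\le3$,

$$
|\partial_\eta^\beta\hat\Psi(k,\eta)|\lesssim\int_0^\infty e^{-as}e^{-|\eta_k(s)+e^{-sJ}\eta|^2/4}ds\lesssim e^{-c|\eta|}.
$$

Therefore $\|\Psi\|_{\lambda_0}<\infty$.

**The data.** Let $\bar m=\int\langle v\rangle^2F_*dv$, and set

$$
h(0)=r\operatorname{Re}\Psi+r^2C_2^2(\langle v\rangle^2-\bar m)F_* .
$$

This has integral zero. Since $1-s+s^2\ge3/4$ for real $s$,
$$F_*+h(0)\ge\big(\tfrac34-r^2C_2^2\bar m\big)F_*.$$
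So $F_*+h(0)-\mu\in\mathcal U_\varepsilon$ for small $r>0$.

**An energy inequality.** Put
$$\|h\|_*^2=\sum_{i+j\le5}\theta^{2j}\|\nabla_x^i\nabla_v^jh\|_{\mathcal H}^2,$$
using full derivative tensors. When we differentiate the equation, the terms contribute as follows.

- The commutator with $Jv\cdot\nabla_v$ acts antisymmetrically on these tensors and contributes nothing.
- The commutator with $v\cdot\nabla_x$ contributes at most $C\theta\|h\|_*^2$. We fix $\theta$ so that $C\theta\le a/8$.
- The linear field term is of lower order: $\|E[h]\cdot\nabla F_*\|_*\lesssim\|E[h]\|_{H^5}\lesssim\|h\|_*^{4/5}\|h\|_{\mathcal H}^{1/5}$.
- The nonlinear term contributes $O(\|h\|_*^3)$. Here we integrate its top-order part by parts, and use $\|E[h]\|_{H^6}\lesssim\|h\|_*$ and $H^2_x\subset L^\infty_x$ for the rest.

By Young's inequality,

$$
\frac d{dt}\|h\|_*\le\frac a4\|h\|_*+C\|h\|_{\mathcal H}+C\|h\|_*^2. \tag{6.3}
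$$

The same energy estimate, with the difference estimate of Section 5, gives local existence by the usual iteration. The solution continues as long as $\|h\|_*$ stays bounded.

**Growth to a fixed size.** Let $r(t)=re^{at}$. Consider an initial time interval on which

$$
\|h\|_{\mathcal H}\le(\|\Psi\|_{\mathcal H}+1)\,r(t),\qquad C\|h\|_*\le a/4, \tag{6.4}
$$

where $C$ is the constant in (6.3). On this interval, (6.3) and Gronwall's inequality give $\|h\|_*\le C_3r(t)$. Hence $\|E[h]\cdot\nabla_vh\|_{\mathcal H}\lesssim r(t)^2$. Duhamel's formula and (6.2) now give

$$
\big\|h(t)-r\operatorname{Re}(e^{z_*t}\Psi)\big\|_{\mathcal H}\le C_4\,r(t)^2 .
$$

The constants $C_3,C_4$ do not depend on $r$. By continuity, (6.4) therefore persists as long as $r(t)\le r_0$, for a small $r_0$ independent of $r$.

The field of $r\operatorname{Re}(e^{z_*t}\Psi)$ has $L^2$ norm $c_0r(t)$ for some $c_0>0$, because $\Psi$ has a single nonzero frequency. Given a large $t_*$, take $r=r_0e^{-at_*}$. If $r_0$ was chosen small enough, then

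$$
\|E(t_*)\|_{L^2}\ge c_0r_0-Cr_0^2\ge\tfrac12c_0r_0=:c_* .
$$

This proves Theorem 2. ∎

## References

- **[BMM]** J. Bedrossian, N. Masmoudi, C. Mouhot, *Landau damping: paraproducts and Gevrey regularity*, Ann. PDE 2 (2016).
- **[BW]** J. Bedrossian, F. Wang, *The linearized Vlasov and Vlasov–Fokker–Planck equations in a uniform magnetic field*, J. Stat. Phys. 178 (2020); arXiv:1805.10756.
- **[Be]** I. B. Bernstein, *Waves in a plasma in a magnetic field*, Phys. Rev. 109 (1958).
- **[CDRW]** F. Charles, B. Després, A. Rege, R. Weder, *The magnetized Vlasov–Ampère system and the Bernstein–Landau paradox*, J. Stat. Phys. 183 (2021); arXiv:2002.11380.
- **[CZZ]** W. Chen, Z. Zhang, J. Zhou, *Global well-posedness for the 3-D MHD equations with partial diffusion in the periodic domain*, Sci. China Math. 65 (2022).
- **[CT]** J.-M. Combes, L. Thomas, *Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators*, Comm. Math. Phys. 34 (1973).
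- **[EN]** K.-J. Engel, R. Nagel, *One-Parameter Semigroups for Linear Evolution Equations*, Springer, 2000.
- **[GNR]** E. Grenier, T. T. Nguyen, I. Rodnianski, *Landau damping for analytic and Gevrey data*, Math. Res. Lett. 28 (2021); arXiv:2004.05979.
- **[GS]** Y. Guo, W. Strauss, *Nonlinear instability of double-humped equilibria*, Ann. Inst. H. Poincaré Anal. Non Linéaire 12 (1995).
- **[H]** E. G. Harris, *Unstable plasma oscillations in a magnetic field*, Phys. Rev. Lett. 2 (1959).
- **[IPWW]** A. D. Ionescu, B. Pausader, X. Wang, K. Widmayer, *Nonlinear Landau damping and wave operators in sharp Gevrey spaces*, arXiv:2405.04473.
- **[Ma]** X. Ma, *Cyclotron damping along a uniform magnetic field*, arXiv:1807.05254.
- **[MV]** C. Mouhot, C. Villani, *On Landau damping*, Acta Math. 207 (2011).
- **[S]** W. M. Schmidt, *Badly approximable systems of linear forms*, J. Number Theory 1 (1969).
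- **[WZ]** J. Wu, X. Zhai, *Global small solutions to the 3D compressible viscous non-resistive MHD system*, arXiv preprint, November 2022.
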